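\documentclass[11pt]{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{thmn}[1]{\par\medskip\noindent\textbf{Theorem #1.}\itshape}{\par\medskip}

\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title{\textbf{Conjugator Length Functions\\ of Polycyclic Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bridson, Riley and Sale ask which functions occur as conjugator length functions of polycyclic groups. We show that the conjugator length of every virtually polycyclic group is at most exponential, and that this bound is attained. We also determine all functions growing at least like $n^4$ that occur for torsion free nilpotent groups of class $2$: they are the functions which compare sizes and heights of rational points on algebraic varieties. As applications, $n^\alpha$ occurs for every real algebraic number $\alpha\geq 4$, and there is a nilpotent group whose conjugator length function is not equivalent to any power of $n$.
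\end{abstract}

\section{Introduction}

Let $G$ be a group with a finite generating subset $S$. To a pair of conjugate elements $x,y\in G$ we attach the least word length of an element $z$ with $zxz^{-1}=y$. The \emph{conjugator length function} $\CL_G(n)$ is the largest value of this quantity over conjugate pairs in the ball of radius $n$. It measures how far a direct search must go in order to solve the conjugacy problem in $G$.

A basic problem is to describe the functions that arise from a given class of groups. For finitely generated groups this was done in \cite{GMO,Vandeputte}, and very large families have been realized by finitely presented groups \cite{GW}. In their survey, Bridson, Riley and Sale pose the problem for polycyclic groups \cite[Open problem 4.12]{BRS}. The conjugacy problem is decidable in these groups, so their conjugator length functions are computable, but the survey records no explicit bound for the whole class.

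Earlier results concern special families. Sale \cite{Sale} bounded the conjugator length of certain groups $\Z^d\rtimes\Z^k$, linearly for $k=1$ and exponentially for $k>1$. Nilpotent groups satisfy polynomial upper bounds \cite{JOR,MMNV}. Bridson and Riley \cite{BR1,BR2} showed that polynomials of arbitrary degree occur, even in class $2$. Most recently, Der\'e and Vandermeersch \cite{DV} proved that the exponents $\alpha$ for which $n^\alpha$ occurs among nilpotent groups are dense in $[2,\infty)$. The purpose of this article is to find the exact ceiling for polycyclic groups, and to pass from examples to a classification in nilpotency class $2$.

For non-decreasing functions we write $f\preceq g$ if $f(n)\leq Cg(Cn)$ for some constant $C$ and all large $n$, and $f\approx g$ if each bounds the other in this sense. By a \emph{two step group} we mean a torsion free, finitely generated nilpotent group of class $2$.

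Our first result gives the ceiling.

\begin{thmn}{\ref{thm:polycyclic}}
Every virtually polycyclic group $G$ satisfies $\CL_G(n)\preceq 2^n$. There is a group of the form $\Z^4\rtimes\Z^2$ with $\CL_G(n)\approx 2^n$.
\end{thmn}

For the upper bound, we join two conjugate elements by a chain of conjugates whose matrix entries are at most exponential in $n$, and then remove repetitions from the chain. The same proof applies to twisted conjugacy.

The next theorem is the main result. The \emph{height} of a nonzero integer vector is $H(x)=|x|/\gcd(x)$. Given vectors $F$ and $G$ of homogeneous integer polynomials, consider the functions
$$
\max_x \frac{H(F(x))}{H(G(x))}\qquad\text{and, when $\deg G=\deg F+1$,}\qquad n^2\max_x\frac{|F(x)|}{|G(x)|}.
$$
Here $x$ runs over the integer solutions of norm at most $n$ of a system of homogeneous equations, with $F(x)$ and $G(x)$ nonzero. We call a function \emph{Diophantine} if it is equivalent to a finite sum of such functions (Definition \ref{def:dioph}).

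\begin{thmn}{\ref{thm:main}}
The conjugator length function of every two step group is Diophantine. Conversely, every Diophantine function $f$ with $n^4\preceq f$ is equivalent to the conjugator length function of a two step group.
\end{thmn}

Related linear algebra appears in the work of Der\'e and Pengitore \cite{DP}. They describe twisted centralizers as kernels of successive maps to abelian groups, and bound kernels and preimages by determinants. In class $2$ we estimate such kernels and preimages by a two-sided formula, which gives the first statement. For the converse, we construct groups in which these maps have short preimages except along a prescribed variety, and prescribed behavior on it.

Theorem \ref{thm:main} lets us import examples from arithmetic geometry. Products of elliptic curves give the following.

\begin{thmn}{\ref{thm:algebraic}}
For every real algebraic number $\alpha\geq4$ there is a two step group $N$ with $\CL_N(n)\approx n^\alpha$.
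\end{thmn}

We also obtain a two step group whose conjugator length function is equivalent to no power of $n$. We know of no earlier nilpotent example with this property, or with an irrational exponent.

These results do not list the conjugator length functions of all polycyclic groups. The classification covers class $2$ from $n^4$ upwards, and the remaining cases are discussed in Section \ref{sec:questions}.

\section{Background}

We write $|\cdot|$ for the Euclidean norm of a vector or matrix. The notation $A\lesssim B$ means $A\leq CB$, where $C$ depends only on the fixed data, such as the group or the polynomials under discussion. We write $A\asymp B$ if $A\lesssim B\lesssim A$. The parameter $n$ is always assumed to be large. Up to $\approx$, the function $\CL_G$ does not depend on $S$, and $\CL_{G\times G'}\approx\CL_G+\CL_{G'}$.

A \emph{form} is a homogeneous polynomial, with integer coefficients unless we say otherwise. A \emph{pencil} is a matrix whose entries are linear forms.

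\subsection{Lattices and heights}

The \emph{covering radius} $\cov(L)$ of a lattice $L$ is the largest distance from a point of its real span to $L$. Suppose that $W$ is a subspace spanned by vectors of $L$ of norm at most $B$, and let $\bar L$ be the orthogonal projection of $L$ to $W^\perp$. Rounding coefficients in $W$ shows that
\begin{equation}\label{eq:cov}
\cov(\bar L)\leq\cov(L)\leq\cov(\bar L)+O(B).
\end{equation}
We also use the transference theorem \cite{Banaszczyk}: for nonzero lattices of bounded rank, $\cov(L)\asymp1/\lambda$, where $\lambda$ is the length of a shortest nonzero vector of the dual lattice.

The height $H(x)$ depends only on the line through $x$. It satisfies $H(x\otimes y)=H(x)H(y)$, and $H(x')\leq H(x)$ if $x'\neq0$ consists of some of the coordinates of $x$. If integer vectors $x_1,\dots,x_r$ form a basis of a subspace $W\leq\R^k$, then $H(W):=H(x_1\wedge\dots\wedge x_r)$ is the covolume of $W\cap\Z^k$ in $W$.

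\subsection{Exterior algebras}

Give the exterior algebra $\Lambda(\Z^d)$ its standard orthonormal basis, and let $\varepsilon(x)$ be left multiplication by $x\in\Z^d$. Then
\begin{equation}\label{eq:car}
\varepsilon(x)\varepsilon(y)+\varepsilon(y)\varepsilon(x)=0,\qquad
\varepsilon(x)\varepsilon(y)^T+\varepsilon(y)^T\varepsilon(x)=(x\cdot y)I .
\end{equation}
Consequently, the skew-symmetric operators $J(x)=\varepsilon(x)-\varepsilon(x)^T$ satisfy
\begin{equation}\label{eq:J}
J(x)s\cdot J(y)s=(x\cdot y)\,|s|^2\qquad\text{for all }s\in\Lambda(\Z^d).
\end{equation}

\subsection{Two step groups}

Let $\omega:\Z^k\times\Z^k\to\Z^p$, with $p\geq 1$, be an alternating bilinear map whose values span $\Q^p$. Choose an integer bilinear map $\beta$ with $\omega(X,X')=\beta(X,X')-\beta(X',X)$. The rule
$$
(X,z)(X',z')=(X+X',\,z+z'+\beta(X,X'))
$$
defines a two step group $N_\omega$. Every two step group has this form, with $\Z^p$ the isolator of the commutator subgroup. The word length of $(X,z)$ is $\asymp|X|+|z|^{1/2}$; see \cite{Osin}.

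\section{Twisted Centralizers and Linear Systems}

For an automorphism $\varphi$ of a nilpotent group $N$, the $i$-th twisted centralizer of \cite{DP} consists of the $y$ with $y\varphi(y)^{-1}\in\gamma_i(N)$. It is mapped homomorphically to $\gamma_i(N)/\gamma_{i+1}(N)$ by $y\mapsto y\varphi(y)^{-1}$, and the kernel is the next twisted centralizer. If $N=N_\omega$ and $\varphi$ is conjugation by $(X,z)$, the only nontrivial such map is given by the pencil
$$
\psi_X:\Z^k\to\Z^p,\qquad\psi_X(w)=\omega(w,X).
$$
An element $(w,*)$ conjugates $(X,z)$ to $(X,z+\psi_X(w))$. Conjugators are therefore solutions of linear systems, a point of view also taken in \cite{BR1}. We measure these systems as follows.

\begin{defn}
Let $M$ be an integer matrix.
\begin{itemize}
\item $\sol(M,R)$ is the least $B\geq0$ such that every $z$ in the integer image of $M$ with $|z|\leq R$ has an integer preimage of norm at most $B$.
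\item $\nu(M)$ is the least $\nu\geq0$ such that every $z$ in the real image has a real preimage of norm at most $\nu|z|$. This also makes sense for real matrices.
\item $\mu(M)$ is the covering radius of the integer kernel of $M$.
\end{itemize}
We put $\kappa_n(M)=1+n^2\nu(M)+\mu(M)$.
\end{defn}

\begin{lemma}\label{lem:sol}
Fix $C\geq1$. For integer matrices $M$ of a fixed size with $|M|\lesssim n$, we have $1+\sol(M,Cn^2)\asymp\kappa_n(M)$.
\end{lemma}
\begin{proof}
Let $L$ be the integer kernel. If $Mw=z$ has an integer solution, then every real solution is within $\mu(M)$ of one. This gives the upper bound.

For the lower bound, let $y$ be a real vector with $|My|\leq n^2/2$, and round it to an integer vector $w$. Then $|Mw|\leq n^2$, and the shortest integer preimage of $Mw$ has norm $\operatorname{dist}(w,L)\geq\operatorname{dist}(y,L)-O(1)$. We can take $y$ orthogonal to $L$ and of norm $n^2\nu(M)/2$. We can also take $y$ in the real kernel at distance $\mu(M)$ from $L$.
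\end{proof}

\begin{prop}\label{prop:formula}
For $N=N_\omega$ we have $\CL_N(n)\approx\max_{|X|\leq n}\kappa_n(\psi_X)$.
\end{prop}
\begin{proof}
Conjugate elements have the form $(X,z)$ and $(X,z')$. By the word length estimate, their shortest conjugator has length comparable to the least norm of an integer solution of $\psi_X(w)=z'-z$. The two elements have length $\lesssim n$ precisely when $|X|\lesssim n$ and $|z|,|z'|\lesssim n^2$. Now apply Lemma \ref{lem:sol}.
\end{proof}

We next express both terms of $\kappa_n$ through determinants.

\begin{defn}\label{def:dioph}
A \emph{datum} $\cD=(P,F,G)$ consists of a finite set $P$ of forms in $d$ variables and two vectors $F,G$ of forms in these variables, where the entries of each vector have a common degree. Let
$$
V_\cD(n)=\{x\in\Z^d \mid |x|\leq n,\ P(x)=0,\ F(x)\neq0,\ G(x)\neq0\}.
$$
With the convention $\max\emptyset=0$, put
$$
h_\cD(n)=\max_{x\in V_\cD(n)}\frac{H(F(x))}{H(G(x))},\qquad
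a_\cD(n)=n^2\max_{x\in V_\cD(n)}\frac{|F(x)|}{|G(x)|},
$$
where $a_\cD$ is defined only if $\deg G=\deg F+1$. A non-decreasing function is \emph{Diophantine} if it is $\approx$ to a finite sum of functions of these two kinds.
\end{defn}

\begin{prop}\label{prop:necessary}
The conjugator length function of a two step group is Diophantine.
\end{prop}
\begin{proof}
We split the maximum in Proposition \ref{prop:formula} according to the rank $r$ of $\psi_X$. Rank $0$ contributes a bounded amount. It can be ignored, since any fixed $X$ with $\psi_X\neq0$ contributes $\gtrsim n^2$. So let $r\geq1$, and write $\Delta_i$ for the vector of $i\times i$ minors of $\psi_X$, with $\Delta_0=1$.

The number $\nu(\psi_X)$ is the reciprocal of the $r$-th singular value, and $|\Delta_i|$ is comparable to the product of the $i$ largest singular values. Hence $\nu(\psi_X)\asymp|\Delta_{r-1}|/|\Delta_r|$. The term $n^2\nu$ thus contributes $a_\cD$ for $\cD=(\Delta_{r+1},\Delta_{r-1},\Delta_r)$.

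Let $W$ be the row space of $\psi_X$ and $L$ its integer kernel, which contains $X\neq0$. The dual lattice $L^*$ is the orthogonal projection of $\Z^k$ to $W^\perp$. For $y\in\Z^k\setminus W$, the primitive vector of $L^*$ in the direction of the projection of $y$ has length $H(W+\R y)/H(W)$. By transference,
$$
\mu(\psi_X)\asymp\max_{y\in\Z^k\setminus W}\frac{H(W)}{H(W+\R y)}.
$$
A shortest nonzero vector of $L^*$ has length at most $1$. After subtracting an integer combination of rows of $\psi_X$ from a lift of this vector, we see that the maximum is attained with $|y|\lesssim|X|$.

For each choice of $r$ rows, let $F(X)$ be their exterior product and form the datum $\cD=(\Delta_{r+1},F,F\wedge y)$ in the variables $(X,y)$. The term $\mu$ contributes the sum of the corresponding functions $h_\cD$.
\end{proof}

\section{Constructing Groups from Pencils}

The converse of Proposition \ref{prop:necessary} needs four constructions. The first embeds an arbitrary pencil into an alternating one. It uses the operators $J(x)$ in the way they appear in Kaplan's groups of Heisenberg type \cite{Kaplan}.

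\begin{lemma}\label{lem:group}
For every pencil $A(x)$ there is a two step group $N$ with
$$
\max_{|x|\leq n}\kappa_n(A(x))\preceq\CL_N(n)\preceq n^4+\max_{|x|\leq n}\kappa_n(A(x)).
$$
\end{lemma}
\begin{proof}
Say $x\in\Z^d$ and $A(x):\Z^k\to\Z^p$. For $s=(s_1,\dots,s_k)\in\Lambda(\Z^p)^k$, let $\pi(s)\in\Z^k$ be the vector of degree zero coefficients. For $X=(x,s)$ and $X'=(x',s')$ in $\Z^d\oplus\Lambda(\Z^p)^k$, define
$$
\omega(X',X)=A(x)\pi(s')-A(x')\pi(s)+\sum_{l=1}^k\big(J(e_i)s_l\cdot s_l'\big)_{i=1}^p .
$$
This map is alternating, and its values span $\Q^p$ by \eqref{eq:J}. Let $N=N_\omega$. If $s=0$, then $\sol(\psi_X,n^2)=\sol(A(x),n^2)$. By Lemma \ref{lem:sol} and Proposition \ref{prop:formula}, it remains to show that $\sol(\psi_X,n^2)\lesssim n^4$ when $|X|\leq n$ and some $s_l$ is nonzero.

Put $M=\psi_X$, $\rho=|s_l|$ and $q=\rho^2$, so that $q\in\Z$ and $1\leq\rho\leq n$. For $v\in\Z^p$, let $Rv$ be the vector with $J(v)s_l$ in position $l$ and zero elsewhere. The degree zero coefficient of $J(v)s_l$ is $c\cdot v$ for an integer vector $c$ with $|c|\leq\rho$. By \eqref{eq:J}, we have $|Rv|=\rho|v|$, and $MRv=qv$ whenever $c\cdot v=0$.

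Suppose that $Mw=z$ with $w$ integral and $|z|\leq n^2$. Write $w=w_0+qw_1$ with $|w_0|\lesssim q$. Then $y=Mw_1=(z-Mw_0)/q$ satisfies $|y|\lesssim n^2/q+n$.

A single solvable equation $a\cdot u=b$ over $\Z$ has a solution of norm $\lesssim|a|+|b|$: reduce all unknowns but the one with the largest coefficient modulo that coefficient. The equation $c\cdot Mw_2=c\cdot y$ is solved by $w_1$, so it has an integer solution with
$$
|w_2|\lesssim\rho n+\rho|y|\lesssim\rho n+n^2/\rho .
$$
The vector $v=y-Mw_2$ is orthogonal to $c$, and $|v|\lesssim\rho n^2+n^3/\rho$. Therefore $w_0+qw_2+Rv$ is an integer preimage of $z$. Its norm is $\lesssim\rho^3n+\rho^2n^2+n^3\lesssim n^4$.
\end{proof}

The second construction confines the difficult systems to an intersection of quadrics. It relies on the classical factorization of a quadratic form in its Clifford algebra.

\begin{lemma}\label{lem:switch}
Let $K(x)$ be a pencil and let $Q_1,\dots,Q_r$ be quadratic forms in $x\in\Z^d$. There is a pencil $A(x)$ with the following properties for $0<|x|\leq n$.
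\begin{enumerate}
\item If all $Q_j(x)$ vanish, then $\kappa_n(K(x))\lesssim\kappa_n(A(x))\lesssim\kappa_n(K(x))+n^3$.
\item Otherwise, $\kappa_n(A(x))\lesssim n^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $K$ by a direct sum of $2^d$ copies changes $\kappa_n$ by a bounded factor. We may thus assume that the target of $K$ is a direct sum of copies of $\Lambda(\Z^d)$. Write $Q_j(x)=x\cdot B_jx$ with $B_j$ integral, and let $D_j=\varepsilon(x)+\varepsilon(B_jx)^T$ act on every copy. By \eqref{eq:car}, $D_j^2=Q_j(x)I$. Let $A(x)$ be the matrix of the system
$$
K(x)u+\sum_jD_jw_j=z_0,\qquad D_jw_j+D_j^Tw_j'=z_j\quad(1\leq j\leq r).
$$
We first prove two facts about the map $(w,w')\mapsto D_jw+D_j^Tw'$.
\begin{itemize}
\item[(a)] Its real kernel is spanned by integer vectors of norm $\lesssim n$.
\item[(b)] Every $z$ in its real image has a real preimage $(w,w')$ of norm $\lesssim n|z|$ with $|D_jw|\leq|z|$.
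\end{itemize}
If $Q_j(x)\neq0$, the kernel consists of the vectors $(D_jv,-D_j^Tv)$, and $(D_jz/Q_j(x),0)$ is a suitable preimage. If $Q_j(x)=0$, then $D_j^2=0$, so the images of $D_j$ and $D_j^T$ are orthogonal. Choose $i$ with $x_i\neq0$. The identity $D_j\varepsilon(e_i)^T+\varepsilon(e_i)^TD_j=x_iI$ shows that the real kernel of $D_j$ equals its real image and that $\nu(D_j)\leq1$. Its transpose shows the same for $D_j^T$. Both facts follow.

Now take an integer solution of the system with right hand side of norm at most $n^2$. Put $t=1$ in case (1). In case (2), assume $Q_1(x)\neq0$ and put $t=|Q_1(x)|\lesssim n^2$. By (a), we can add to each $(w_j,w_j')$ a $t$-fold multiple of an integer kernel vector so that it lies within $O(tn)$ of the preimage of $z_j$ given by (b). After this change,
$$
|(w_j,w_j')|\lesssim n^3\qquad\text{and}\qquad|D_jw_j|\lesssim tn^2 .
$$

In case (1), $D_jw_j$ is the orthogonal projection of $z_j$ to the image of $D_j$, so it has not changed. Thus $u$ solves a system with matrix $K(x)$ and right hand side of norm $\lesssim n^2$. Replacing $u$ by a shortest solution gives the upper bound, by Lemma \ref{lem:sol}. Taking $z_1=\dots=z_r=0$ forces $K(x)u=z_0$, which gives the lower bound.

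In case (2), also reduce the entries of $u$ modulo $t$. The first equation still holds modulo $t$, so $z_0-K(x)u-\sum_j D_jw_j=Q_1(x)v$ for an integer vector $v$ with $|v|\lesssim n^2$. Adding $(D_1v,-D_1^Tv)$ to $(w_1,w_1')$ gives an exact solution of norm $\lesssim n^3$.
\end{proof}

The third construction replaces a matrix of forms of high degree by a pencil. At the same time it divides the covering radius by a chosen power of the height.

\begin{lemma}\label{lem:linear}
Let $\Psi$ be a matrix of forms of degree $k\geq1$ in $d\geq2$ variables, and let $j\geq0$. There is a pencil $K$ such that, for all nonzero $\xi\in\Z^d$ with $|\xi|\lesssim|\xi_1|$,
\begin{align*}
|\xi|^{k-1}\nu(\Psi(\xi))&\lesssim\nu(K(\xi))\lesssim|\xi|^{k-1}\nu(\Psi(\xi))+1,\\
H(\xi)^{-j}\mu(\Psi(\xi))&\lesssim\mu(K(\xi))\lesssim H(\xi)^{-j}\mu(\Psi(\xi))+|\xi|.
\end{align*}
\end{lemma}
\begin{proof}
We work with vectors of forms in new variables $Z=(Z_1,\dots,Z_d)$, which we identify with their lists of coefficients. For $a<b$ put $\ell_{ab}=\xi_aZ_b-\xi_bZ_a$. Define
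$$
K(\xi)(u,v)=\xi_1\Psi(Z)u+T(v),\qquad T(v)=\sum_{a<b}\ell_{ab}v_{ab},
$$
where $u$ is a vector of forms of degree $j$ and each $v_{ab}$ is a vector of forms of degree $j+k-1$. This is linear in $\xi$. Let $g=\gcd(\xi)$, $\eta=\xi/g$ and $\theta=\xi/|\xi|$. We record three facts.
\begin{itemize}
\item[(a)] The real image of $T$ consists of the vectors of real forms that vanish at $\xi$. The rank of $T$ is thus the same for all real $\xi\neq0$, and compactness of the unit sphere gives $\nu(T)\lesssim1/|\xi|$.
\item[(b)] If an integral $z$ in the target vanishes at $\xi$, then $gz$ is in the integer image of $T$. Moreover, every integer is the value at $\eta$ of a form of degree $j$. Both claims are clear after a change of variables in $\GL_d(\Z)$ that moves $\eta$ to $e_1$.
\item[(c)] The real kernel of $T$ is spanned by integer vectors of norm $\lesssim|\xi|$. Indeed, the relations $\xi_1\ell_{ab}=\xi_a\ell_{1b}-\xi_b\ell_{1a}$ eliminate the $v_{ab}$ with $a>1$. The linear forms $\ell_{1b}$ are independent, so their syzygies are generated by the Koszul relations.
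\end{itemize}

If $K(\xi)(u,v)=z$, then $\xi_1\Psi(\theta)u(\theta)=z(\theta)$, and $|u(\theta)|\lesssim|u|$. Conversely, suppose that $\xi_1\Psi(\theta)y=z(\theta)$ for a real vector $y$. Taking $u=(\theta\cdot Z)^jy$ and using (a), we find a real preimage $(u,v)$ of $z$ with
\begin{equation}\label{eq:lift}
u(\theta)=y,\qquad|(u,v)|\lesssim|y|+|z|/|\xi| .
\end{equation}
Every real vector is $z(\theta)$ for some $z$ of comparable norm, and $\nu(\xi_1\Psi(\theta))\asymp|\xi|^{k-1}\nu(\Psi(\xi))$. This proves the estimates for $\nu$.

Let $L$ and $L'$ be the integer kernels of $K(\xi)$ and $\Psi(\xi)$. The map $(u,v)\mapsto u(\eta)=H(\xi)^ju(\theta)$ sends $L$ to $L'$. It is surjective by (b), because $g$ divides $\xi_1$. Let $W$ be its kernel in the real span of $L$.

The space $W$ is spanned by vectors of $L$ of norm $\lesssim|\xi|$. To see this, note that if $u(\eta)=0$, then $u$ is a real combination of vectors $\ell_{ab}u'$, where $u'$ is a monomial times a basis vector. Each of these is completed to an element of $L\cap W$ by setting $v_{ab}=-\xi_1\Psi(Z)u'$. The elements of $W$ with $u=0$ are covered by (c).

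By \eqref{eq:lift} with $z=0$, the shortest preimage of a vector $y$ in the real span of $L'$ has norm $\asymp H(\xi)^{-j}|y|$. The projection of $L$ to $W^\perp$ therefore has covering radius $\asymp H(\xi)^{-j}\cov(L')$. Now \eqref{eq:cov} gives the estimates for $\mu$.
\end{proof}

The last construction is the usual reduction of polynomial equations to quadratic ones. We carry it out in base $m$ so that the new unknowns stay small.

\begin{lemma}\label{lem:digits}
Fix $C\geq1$ and a finite system $\Sigma$ of equations and non-strict inequalities between integer polynomials in $m$ and $t=(t_1,\dots,t_d)$. There are quadratic forms in variables $\xi=(m,e,t,t')$ whose set $Y$ of common integer zeros has the following properties.
\begin{enumerate}
\item $|\xi|\lesssim|m|$ for all $\xi\in Y$.
\item If $\xi\in Y$ and $e\neq0$, then $(m/e,t/e)$ satisfies $\Sigma$.
\item Every integer solution of $\Sigma$ with $m\geq2$ and $|t|\leq Cm$ extends to a point of $Y$ with $e=1$.
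\end{enumerate}
\end{lemma}
\begin{proof}
Replace each inequality $A\geq0$ by the statement that $A$ is the sum of the squares of four new quantities. Break the evaluation of all polynomials into single additions and multiplications. At a solution as in (3), Lagrange's theorem allows all the quantities involved to be integers of size $\lesssim m^k$, for a fixed $k$.

Represent each quantity as $c(m)$, where $c(Z)$ is a polynomial of degree less than $k$ with new unknown coefficients. In the situation of (3), expansion in base $m$ provides integer coefficients of size $\lesssim m$. Every condition now reads $r(m)=0$, where $r$ is of the form $cc'-c''$, $c+c'-c''$ or $c-c'$, or is the difference of $c$ and an original variable or a constant.

Replace $r(m)=0$ by the identity $r(Z)=(Z-m)q(Z)$, where $q$ has new unknown coefficients. Comparing coefficients gives equations of degree at most $2$, and every rational solution of these yields a solution of $\Sigma$. In the situation of (3), $q$ has integer coefficients. They satisfy $mq_i=q_{i-1}-r_i$ with $q_{-1}=0$ and $|r_i|\lesssim m^2$, so $|q_i|\lesssim m$.

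Homogenize the equations to degree $2$ using $e$. Finally, add four variables and one equation stating that the sum of the squares of all variables is $C'm^2$. This gives (1). For a large integer $C'$ it preserves (3), again by Lagrange's theorem.
\end{proof}

\section{Precise Conjugator Length of Two Step Nilpotent Groups}

We now combine the constructions of the previous section.

\begin{thm}\label{thm:main}
The conjugator length function of every two step group is Diophantine. Conversely, every Diophantine function $f$ with $n^4\preceq f$ is equivalent to the conjugator length function of a two step group.
\end{thm}
\begin{proof}
The first statement is Proposition \ref{prop:necessary}. For the second, we may take direct products. It is thus enough to find, for $g=h_\cD$ or $g=a_\cD$, a two step group $N$ with $g\preceq\CL_N\preceq g+n^4$.

In both cases we choose a system $\Sigma$, take the set $Y$ from Lemma \ref{lem:digits}, and construct a pencil $K$ such that
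\begin{equation}\label{eq:goal}
g(n)\preceq n^2+\max\{\kappa_n(K(\xi))\mid\xi\in Y,\ 0<|\xi|\leq n\}\preceq g(n)+n^3 .
\end{equation}
Lemmas \ref{lem:switch} and \ref{lem:group} then provide $N$, since $n^2\preceq\CL_N$ for every two step group. Note that Lemma \ref{lem:linear} applies at every nonzero point of $Y$, with $\xi_1=m$. Write $\cD=(P,F,G)$ and fix an integer $k$ larger than $\deg F$ and $\deg G$.

\medskip
\textbf{Case 1: $g=a_\cD$.} The unknowns of $\Sigma$ are $m$, $x$ and $c_0,\dots,c_{k-1}$. Define the form
\begin{equation}\label{eq:Phi}
\Phi=\sum_{i=0}^{k-1}c_i\,m^ie^{k-1-i}
\end{equation}
of degree $k$. With $e$ set equal to $1$, let $\Sigma$ be the system
$$
P(x)=0,\quad|F(x)|^2\geq1,\quad|G(x)|^2\geq1,\quad\Phi^2|F(x)|^2\geq m^{2k-2}|G(x)|^2 .
$$
Let $K$ be given by Lemma \ref{lem:linear} for the $1\times1$ matrix $\Psi=\Phi$ and $j=0$. Let $\xi\in Y$ with $0<|\xi|\leq n$. If $\Phi(\xi)=0$, then $\kappa_n(K(\xi))\lesssim n^2$. Otherwise
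$$
n^2+\kappa_n(K(\xi))\asymp n^2+n^2\,\frac{|m|^{k-1}}{|\Phi(\xi)|}.
$$
If $e=0$, then $\Phi(\xi)=c_{k-1}m^{k-1}$, and this expression is $\lesssim n^2$. If $e\neq0$, then $\xi/e$ satisfies $\Sigma$, so $x\in V_\cD(n)$ by homogeneity. The last inequality of $\Sigma$ is also homogeneous, because $\deg G=\deg F+1$. Hence $|m|^{k-1}/|\Phi(\xi)|\leq|F(x)|/|G(x)|$. This proves the upper bound in \eqref{eq:goal}.

For the lower bound, we need only consider $x\in V_\cD(n)$ with $|F(x)|\geq|G(x)|$. Put $m=\lceil|x|\rceil+2$ and $b=m^{k-1}|G(x)|/|F(x)|$, so that $1\lesssim b\leq m^{k-1}$. Let the $c_i$ be the digits of $\lceil b\rceil$ in base $m$. This solves $\Sigma$ and extends to $\xi\in Y$ with $e=1$ and $|\xi|\lesssim n$. At this point $m^{k-1}/\Phi(\xi)\asymp|F(x)|/|G(x)|$, as required.

\medskip
\textbf{Case 2: $g=h_\cD$.} Now let the $c_i$ be vectors with as many entries as $F$, and add vectors $c_i'$ with as many entries as $G$. Define $\Phi$ and $\Phi'$ from them as in \eqref{eq:Phi}. With $e=1$, let $\Sigma$ be the system
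\begin{gather*}
P(x)=0,\quad|F(x)|^2\geq1,\quad|G(x)|^2\geq1,\\
\Phi\wedge F(x)=0,\quad\Phi'\wedge G(x)=0,\quad|\Phi|^2\geq m^{2k},\quad|\Phi'|^2\geq m^{2k}.
\end{gather*}
Put $\Theta=\Phi\otimes\xi^{\otimes k}$. Let $\Psi(\xi)$ be the linear map
$$
U\mapsto\Theta\wedge(U\Phi')
$$
on matrices $U$ of the appropriate size. Its entries are forms of degree $3k$. Let $K$ be given by Lemma \ref{lem:linear} for $\Psi$ and $j=k$.

Let $\xi\in Y$ with $0<|\xi|\leq n$. If $\Phi$ or $\Phi'$ vanishes at $\xi$, then $\Psi(\xi)=0$ and $\kappa_n(K(\xi))\lesssim n^2$. Assume that neither does. All nonzero singular values of $\Psi(\xi)$ equal $|\Theta||\Phi'|$, so
\begin{equation}\label{eq:nuK}
\nu(K(\xi))\lesssim1+\frac{|\xi|^{2k-1}}{|\Phi||\Phi'|}.
\end{equation}
Let $\vartheta$ and $\phi$ be the primitive integer vectors in the directions of $\Theta$ and $\Phi'$. The integer kernel of $\Psi(\xi)$ consists of the $U$ with $U\phi=\lambda\vartheta$ for some $\lambda\in\Z$. Every $\lambda$ occurs, since $\phi$ is primitive. In the real kernel, the hyperplanes $\lambda=0$ and $\lambda=1$ are at distance $|\vartheta|/|\phi|$. The first of them is spanned by integer matrices of norm at most $|\phi|$. By \eqref{eq:cov},
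$$
\frac{|\vartheta|}{2|\phi|}\leq\mu(\Psi(\xi))\leq\frac{|\vartheta|}{2|\phi|}+O(|\phi|).
$$
We have $|\vartheta|=H(\Phi)H(\xi)^k$ and $|\phi|=H(\Phi')\lesssim H(\xi)^k$. Lemma \ref{lem:linear} therefore gives
\begin{equation}\label{eq:muK}
\frac{H(\Phi)}{H(\Phi')}\lesssim\mu(K(\xi))\lesssim\frac{H(\Phi)}{H(\Phi')}+n .
\end{equation}

If $e=0$, then $\Phi=m^{k-1}c_{k-1}$ and $\Phi'=m^{k-1}c'_{k-1}$. The right hand sides of \eqref{eq:nuK} and \eqref{eq:muK} are then $\lesssim n$, so $\kappa_n(K(\xi))\lesssim n^3$. If $e\neq0$, then $x\in V_\cD(n)$, and $\Phi,\Phi'$ are multiples of $F(x),G(x)$ of norm at least $|m|^k$. Hence $\nu(K(\xi))\lesssim1$ and $\mu(K(\xi))\lesssim h_\cD(n)+n$. This proves the upper bound in \eqref{eq:goal}.

For the lower bound, let $x\in V_\cD(n)$ and $m=\lceil|x|\rceil+2$. Take the least positive integer multiples of $F(x)$ and $G(x)$ that have norm at least $m^k$. They have norm $\lesssim m^k$, so they can be written as $\sum c_im^i$ and $\sum c_i'm^i$ with $|c_i|,|c_i'|\lesssim m$. This solves $\Sigma$. If $C$ in Lemma \ref{lem:digits} was chosen large enough, the solution extends to $\xi\in Y$ with $e=1$ and $|\xi|\lesssim n$. By \eqref{eq:muK}, $\mu(K(\xi))\gtrsim H(F(x))/H(G(x))$.
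\end{proof}

\section{Virtually Polycyclic Groups}

For nilpotent groups, Cramer's rule yields a small integral conjugator, as in \cite{DP}. For polycyclic groups we ask only for a small \emph{real} conjugator. It is provided by the following nonlinear substitute for Cramer's rule.

\begin{thm}[see \cite{BasuRoy}]\label{thm:ball}
Consider real algebraic sets defined by a fixed number of integer polynomials of bounded degree in a fixed number of variables. There is a constant $C$ such that, if all coefficients have absolute value at most $B\geq2$, then every connected component contains a point of norm at most $B^C$.
\end{thm}

We use it to move along a path in a Lie group in which the given group is cocompact. This is a version of the familiar syndetic hull of a solvable linear group.

\begin{prop}\label{prop:orbit}
Let $\Gamma\leq\GL_d(\Z)$ be virtually polycyclic with a fixed finite generating subset. There is a constant $C$ such that, for all $a\in\Z^d$ and $b\in\Gamma a$, some element of word length at most $(2+|a|+|b|)^C$ sends $a$ to $b$.
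\end{prop}
\begin{proof}
Put $B=2+|a|+|b|$, and call a vector or matrix \emph{small} if its norm is at most $B^{O(1)}$. Multiplying $b$ by one of finitely many coset representatives, we may pass to a subgroup of finite index. We thus assume that the Zariski closure $\mathbf G$ of $\Gamma$ is connected and solvable, and that $\Gamma$ lies in the identity component $\mathcal G$ of the Lie group $\mathbf G(\R)$. Then $\mathbf G=\mathbf U\rtimes\mathbf T$ over $\Q$, with $\mathbf U$ unipotent and $\mathbf T$ a torus \cite{Borel}. Elements of $\mathbf G$ have determinant $1$, so inverses of small elements are small.

\emph{Step 1: a cocompact hull.} Let $\mathbf N$ be the Zariski closure of $\Gamma\cap\mathbf U$. It contains $[\Gamma,\Gamma]$, and hence $[\mathbf G,\mathbf G]$. The group $\Gamma\cap\mathbf U$ is cocompact in $\mathbf N(\R)$ by \cite[Ch.~II]{Raghunathan}. The connected abelian Lie group $\mathcal G/\mathbf N(\R)$ is the product of a compact torus and some $\R^q$. Let $\chi:\mathcal G\to\R^q$ be the projection.

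Then $\Gamma\cap\mathbf U$ is cocompact in $\ker\chi$, and $\chi(\Gamma)$ is cocompact in its real span $W$. It follows that there is a compact set $\Omega\subseteq\mathcal G$, containing $1$, with
$$
\chi^{-1}(W)\subseteq\Omega\,\Gamma .
$$

\emph{Step 2: a path.} Choose $\gamma\in\Gamma$ with $\gamma a=b$. By Theorem \ref{thm:ball}, the component of $\{g\in\mathbf G(\R)\mid ga=b\}$ containing $\gamma$ contains a small element $s$. Then $s\in\mathcal G$, and $s^{-1}\gamma$ lies in the identity component of the stabilizer of $a$.

Write $s=u\tau$ with $u\in\mathbf U(\R)$ and $\tau\in\mathbf T(\R)^\circ$. The factors are fixed polynomial functions of $s$, so they are small. Write $u=\exp Y_1$ and $\tau=\exp Y_2$, with $Y_1$ and $Y_2$ in the real Lie algebras of $\mathbf U$ and $\mathbf T$.

For $0\leq t\leq1$, the matrix $\exp(tY_1)$ is a fixed polynomial in $t$ and $u$, so it is small. The eigenvalues of $\exp(tY_2)$ have absolute values $|\lambda|^t$, where $\lambda$ runs over the eigenvalues of $\tau$. Since $\mathbf T$ is diagonal in a fixed complex basis, $\exp(tY_2)$ is small as well.

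By connectedness, $s^{-1}\gamma=\exp Y_3\cdots\exp Y_l$ for some $Y_3,\dots,Y_l$ in the Lie algebra of the stabilizer of $a$. We need no bound on these elements. The path
$$
g(t)=\exp(tY_1)\exp(tY_2)\cdots\exp(tY_l),\qquad0\leq t\leq1,
$$
joins $1$ to $\gamma$, and all vectors $g(t)a=\exp(tY_1)\exp(tY_2)a$ are small. Moreover $\chi(g(t))=t\chi(\gamma)\in W$, so the path lies in $\Omega\,\Gamma$.

\emph{Step 3: rounding.} Fix a compact neighborhood $O$ of $1$ in $\mathcal G$. Choose $0=t_0<\dots<t_r=1$ with $g(t_{i+1})g(t_i)^{-1}\in O$ for all $i$. Choose $\gamma_i\in\Gamma$ with $g(t_i)\in\Omega\gamma_i$, taking $\gamma_0=1$ and $\gamma_r=\gamma$. Every $\gamma_{i+1}\gamma_i^{-1}$ lies in the finite set $\Gamma\cap\Omega^{-1}O\Omega$, which does not depend on $a$ or $b$.

The vectors $\gamma_ia$ form a chain of small integer vectors from $a$ to $b$, and each step applies an element of this finite set. Delete the part of the chain between any two equal terms. There are only $B^{O(1)}$ small integer vectors, so the remaining chain has length $B^{O(1)}$. The product of its steps is the required element.
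\end{proof}

\begin{thm}\label{thm:polycyclic}
Every virtually polycyclic group $G$ satisfies $\CL_G(n)\preceq 2^n$. There is a group of the form $\Z^4\rtimes\Z^2$ with $\CL_G(n)\approx 2^n$.
\end{thm}
\begin{proof}
By the Auslander--Swan theorem \cite[Ch.~5]{Segal}, $G$ embeds in some $\GL_d(\Z)$. Elements of length at most $n$ become matrices of norm $2^{O(n)}$. Apply Proposition \ref{prop:orbit} to the image of $G$ acting by conjugation on the integer $d\times d$ matrices, with the image of $S$ as generating subset. The resulting word is a conjugator of length $2^{O(n)}$. The example is given in Section \ref{sec:exp}.
\end{proof}

For a fixed $\varphi\in\Aut(G)$, we may instead embed $G\rtimes_\varphi\langle t\rangle$ in $\GL_d(\Z)$ and let $G$ act by conjugation. Since $z(xt)z^{-1}=zx\varphi(z)^{-1}t$, the same exponential bound holds for $\varphi$-twisted conjugators.

\section{Some Examples}

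\subsection{An exponential example}\label{sec:exp}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $G=(\Z^2\oplus\Z^2)\rtimes\langle s,t\rangle$, where the commuting generators act by
$$
s(x,y)=(x,x+y),\qquad t(x,y)=(Ax,Ay).
$$
Put $j=\tr(A^n)\geq2^n$, so that $A^n+A^{-n}=jI$. The elements $(e_1,0)$ and $(e_1,je_1)=(e_1,A^ne_1+A^{-n}e_1)$ have length $\lesssim n$, and they are conjugate by $s^j$.

If a conjugator projects to $s^lt^i\in\Z^2$, then $A^ie_1=e_1$. This forces $i=0$, and then $l=j$. Hence $2^n\preceq\CL_G(n)$.

\subsection{A function that is not a power}

Let $E\subset\mathbb P^2$ be the elliptic curve $y^2+y=x^3-x$. The group $E(\Q)$ is infinite cyclic, say with generator $p$. By the theory of the canonical height \cite[Ch.~VIII]{Silverman}, there is a constant $c>0$ with
\begin{equation}\label{eq:NT}
\log H(jp)=cj^2+O(1)\qquad(j\in\Z).
\end{equation}

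\begin{prop}
There is a two step group whose conjugator length function is not equivalent to $n^\alpha$ for any real $\alpha$.
\end{prop}
\begin{proof}
Let $\cD$ consist of the cubic form defining $E$, together with $F=x^{\otimes5}$ and $G=1$. By \eqref{eq:NT}, $h_\cD(n)=n^{5-o(1)}$. So Theorem \ref{thm:main} applies to $h_\cD$, and the only possible exponent is $5$. But for $n_j=\lceil\exp(c(j+\frac12)^2)\rceil$, any fixed $C$ and large $j$, we have $h_\cD(Cn_j)\lesssim\exp(5cj^2)=o(n_j^5)$.
\end{proof}

\subsection{Algebraic exponents}

On a power of $E$, logarithmic heights are quadratic forms up to a bounded error, and the best constant in an inequality between them can be irrational. The same mechanism underlies Cutkosky's irrational invariants of divisors \cite{Cutkosky}. Height comparisons on elliptic curves were used to encode arithmetic in \cite{GPV}.

We start with the linear algebra. Let $\mathcal V\subset\Z^r$ consist of the vectors $e_a$ and $e_a\pm e_b$ with $a<b$. Call a matrix \emph{admissible} if it is a sum of matrices $ww^T$ with $w\in\mathcal V$. Every diagonally dominant symmetric integer matrix with positive diagonal is admissible.

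\begin{lemma}\label{lem:forms}
Let $\alpha>0$ be a real algebraic number. There are integers $r,q\geq1$ and $D\geq2$, admissible $r\times r$ matrices $L,A_1,\dots,A_k$, and a unit vector $v\in\R^r$ such that
\begin{enumerate}
\item $\tr(LM)\leq(\alpha+q)\max_i\tr(A_iM)$ for every positive semidefinite $M$;
\item $v^TLv=(\alpha+q)D$, and $v^TA_iv=D$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose rational numbers $a<\alpha<b$ such that $[a,b]$ contains no other conjugate of $\alpha$. Every real embedding of the field $\mathbb K=\Q(\alpha,\sqrt{(\alpha-a)(b-\alpha)})\subset\R$ fixes $\alpha$. Let the entries of $u\in\R^r$ form a $\Q$-basis of $\mathbb K$, and put $v=u/|u|$.

The map $B\mapsto u^TBu$ from rational symmetric matrices to $\mathbb K$ is surjective. Choose a rational symmetric $L_0$ with $u^TL_0u=\alpha\,u^Tu$. Let $B_1,\dots,B_k$ be a nonempty list of integer matrices which spans the kernel and is closed under negation. By extension of scalars, their real span consists of the real symmetric $B$ with $\sigma(u)^TB\sigma(u)=0$ for all embeddings $\sigma:\mathbb K\to\mathbb C$.

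We claim that there is a positive semidefinite $S$ with
$$
\sigma(u)^TS\sigma(u)=\sigma(u)^T(\alpha I-L_0)\sigma(u)\qquad\text{for all }\sigma .
$$
The space $\R^r$ is the direct sum of the lines through $\sigma(u)$ for real $\sigma$, and the planes with bases $\operatorname{Re}\sigma(u),\operatorname{Im}\sigma(u)$ for the pairs of complex embeddings. We define $S$ as an orthogonal sum of forms on these subspaces. For real $\sigma$ the right hand side is $(\alpha-\sigma(\alpha))|\sigma(u)|^2=0$, and we take the zero form. On a plane, the condition prescribes only $S_{11}-S_{22}$ and $S_{12}$, so a positive definite form satisfies it. This proves the claim.

Thus $\alpha I-L_0-S$ is a real combination of the $B_i$. Hence there is a constant $C$ such that, for positive semidefinite $M$,
$$
\tr(L_0M)\leq\alpha\tr M+C\max_i\tr(B_iM),
$$
and the maximum here is non-negative. Choose $D\geq2$ such that $DL_0$ is integral and all $A_i=DI+B_i$ are admissible. Then choose $q\geq DC$ such that $L=D(L_0+qI)$ is admissible. Both statements follow.
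\end{proof}

\begin{thm}\label{thm:algebraic}
For every real algebraic number $\alpha\geq4$ there is a two step group $N$ with $\CL_N(n)\approx n^\alpha$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:main}, it suffices to find a datum with $h_\cD(n)\approx n^\alpha$. We use the notation of Lemma \ref{lem:forms} and put $s=2r(r+1)+3$.

We need the following fact. There is a constant $c_0>0$ such that every symmetric integer $r\times r$ matrix $M$ with all eigenvalues at least $c_0$ can be written as
\begin{equation}\label{eq:gram}
M=\sum_{l=1}^sj_lj_l^T,\qquad j_l\in\Z^r .
\end{equation}
Indeed, by the theorem of Hsia, Kitaoka and Kneser \cite{HKK}, a positive definite integral form of rank at least $2r+3$ represents every positive definite form of rank $r$ which it represents over all $\Z_\ell$ and whose minimum is large enough. The local condition holds here. The matrix $M$ is an integer combination of $r(r+1)/2$ matrices $ww^T$ with $w\in\mathcal V$, and every $\ell$-adic integer is a sum of four squares.

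For arbitrary $j_1,\dots,j_s\in\Z^r$, define $M$ by \eqref{eq:gram}, and put $p_{l,w}=(w\cdot j_l)p\in E(\Q)$ for $w\in\mathcal V$. For $A\in\{L,A_1,\dots,A_k\}$, fix an expression $A=\sum_w m_w\,ww^T$ with integers $m_w\geq0$. Let $p_A=\bigotimes_{l,w}p_{l,w}^{\otimes m_w}$ be the corresponding Segre product. By \eqref{eq:NT},
$$
\log H(p_A)=c\tr(AM)+O(1).
$$
The tuples $((p_{l,w}),p_{A_1},\dots,p_{A_k})$ are exactly the rational points of a closed subvariety of a product of projective spaces, namely the graph of a morphism defined on $E^{rs}$. Let $P$ be a set of multihomogeneous equations for it. Its variable $x$ has one block of coordinates for each projective space. Let $F$ be the vector of forms defining $p_L$, multiplied by the product of the squared norms of all blocks. Let $G=x^{\otimes q}$.

Suppose that $x\in V_\cD(n)$. All its blocks are nonzero, so it determines a matrix $M$. With $T=\max_i\tr(A_iM)$, we have $n\geq H(x)\gtrsim e^{cT}$. Lemma \ref{lem:forms}(1) gives
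$$
\frac{H(F(x))}{H(G(x))}\lesssim\frac{e^{c(\alpha+q)T}}{H(x)^q}\lesssim H(x)^\alpha\leq n^\alpha .
$$

Conversely, given $n$, round the entries of $\frac{\log n}{cD}vv^T$ to integers and add a large fixed multiple of $I$. The resulting matrix $M$ has the form \eqref{eq:gram}. By Lemma \ref{lem:forms}(2), $H(p_{A_i})\asymp n$ and $H(p_L)\asymp n^{\alpha+q}$. Also $H(p_{l,w})\lesssim e^{2c\tr M}\lesssim n$, since $D\geq2$. Taking every block to be primitive gives a point $x$ with $|x|\lesssim n$ and $H(F(x))/H(G(x))\gtrsim n^\alpha$.
\end{proof}

\section{Future Questions}\label{sec:questions}

The threshold $n^4$ in Theorem \ref{thm:main} comes from Lemma \ref{lem:group}, whereas the natural lower limit for two step groups is $n^2$.

\begin{ques}
Does every Diophantine function $f$ with $n^2\preceq f$ occur for a two step group? Is the conjugator length function of a nilpotent group of higher class always Diophantine?
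\end{ques}

Each of our examples is either polynomially bounded or exponential.

\begin{ques}
Is there a polycyclic group whose conjugator length function is neither?
\end{ques}

For exponents above $4$, Theorem \ref{thm:main} turns the last question into one about rational points on varieties.

\begin{ques}
Is there a two step group $N$ with $\CL_N(n)\approx n^\alpha$ for a transcendental $\alpha$?
\end{ques}

\end{document}
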